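# Every ZND detonation is unstable at large activation energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every planar ZND detonation of an ideal gas with a one-step exothermic Arrhenius reaction, overdriven or Chapman–Jouguet, is one-dimensionally spectrally unstable once the activation energy $E$ is large enough. If the temperature rises behind the shock, from $T_N$ to a maximum $T_{\max}$, then the number of modes with growth rate at least one, in induction-time units, is $\exp\{(1/T_N-1/T_{\max}+o(1))E\}$.

## 1. Introduction

### Previous results

The normal-mode theory of detonations is due to Erpenbeck [Er]. Computations show that instability increases with the activation energy [Er, LS, BHLZ], and they also find non-oscillatory unstable modes [HL]. Formal large-$E$ theories were developed by Buckmaster–Neves [BN], Short [Sh] and Clavin–He [CH].

The rigorous results are of a different kind.

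- Zumbrun [Z1] proved one-dimensional stability for small heat release and for high overdrive. He also made Erpenbeck's high-frequency cutoff uniform for bounded $E$.
- Lafitte–Williams–Zumbrun [LWZ] proved Erpenbeck's multidimensional instability theorem, which requires large transverse wave numbers.
- Jung–Yang–Zumbrun [JYZ] proved stability criteria for Majda's simplified model.

The survey [Z2] lists "1D instability of ZND detonations in the high-activation energy limit" as an open problem. I know of no earlier proof of one-dimensional instability for any ZND wave of the ideal-gas Arrhenius model. We solve this problem for all parameter values and find the exponential size of the unstable spectrum.

### Setting

We use Lagrangian coordinates moving with the wave, scaled so that the mass flux is 1:
$$U_t+F(U)_x=R(U),\qquad U=(\tau,u,e,z)^T,$$
$$F=U+(-u,p,pu,0)^T,\qquad R=(0,0,0,-r)^T.$$
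Here $\gamma>1$, $e=p\tau/(\gamma-1)+u^2/2+qz$ and $T=p\tau$. The reaction rate is $r=\rho z$, with Arrhenius factor $\rho=k_0e^{-E/T}$. Put $c=(\gamma p/\tau)^{1/2}$.

The fresh gas $U_f$ fills $x<0$ and does not react. It has $z=1$, $p_f>0$ and Mach number $\mathrm{Ma}=1/c_f>1$. Set
$$P=p_f+\tau_f,\qquad \tau_*=\frac{\gamma P}{\gamma+1},\qquad \tau_N=2\tau_*-\tau_f,\qquad H(\tau)=\frac{\gamma\tau(P-\tau)}{\gamma-1}+\frac{\tau^2}2 .$$
For $0<q\le q_{CJ}:=H(\tau_*)-H(\tau_N)$, the ZND profile $\bar U$ on $x\ge0$ is given by
$$p=P-\tau,\qquad u=\tau-\tau_N,\qquad H(\tau)=H(\tau_N)+q(1-z),\qquad z'=-\rho z,\quad z(0)=1.$$
Along it, $\tau$ increases from $\tau_N$ to a limit $\tau_b\le\tau_*$, and $c>1$. The Chapman–Jouguet (CJ) case is $q=q_{CJ}$, where $\tau_b=\tau_*$ and $c\to1$. The function $T(\tau)=\tau(P-\tau)$ is largest at $P/2$.

Let $A=F_U(\bar U)$ and $[U]=\bar U(0)-U_f$. As in [Er, JLW, Z1], a number $\lambda$ with $\operatorname{Re}\lambda>0$ is an *unstable eigenvalue* if the solution of
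$$\lambda V+(AV)'=R_U(\bar U)V\quad(x>0),\qquad AV(0)=\lambda[U]-R(\bar U(0))\tag{1.1}$$
is bounded. This describes a normal mode with shock displacement $e^{\lambda t}$. Multiplicity means order as a zero of the stability function of Section 2.

The constant $k_0$ only fixes the scale of $x$ and $t$. We choose it so that
$$\omega:=E\rho=e^{E\psi(\tau)},\qquad \psi(\tau):=\frac1{T(\tau_N)}-\frac1{T(\tau)}.$$
When the temperature rises behind the shock, this makes the induction time of order one. Put
$$\Delta=\max_{[\tau_N,\tau_b]}\psi=\frac1{T_N}-\frac1{T_{\max}},\qquad \psi_b=\psi(\tau_b).$$
Then $\Delta>0$ exactly when $\tau_N<P/2$, that is, when $\gamma(3-\gamma)\mathrm{Ma}^2>3\gamma-1$. This requires $\gamma<3$. For $\gamma=1.4$ it holds whenever $\mathrm{Ma}\ge1.2$.

### Results

Fix any $\gamma>1$, any fresh state as above, and any $q\in(0,q_{CJ}]$.

**Theorem 1.** For all sufficiently large $E$ there is a real unstable eigenvalue. If $\tau_N\le P/2\le\tau_b$, the number of real unstable eigenvalues tends to infinity with $E$.

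**Theorem 2.**

(a) For every $\varepsilon>0$ and all large $E$, every unstable eigenvalue satisfies $|\lambda|\le e^{(\Delta+\varepsilon)E}$. The sum of their real parts, with multiplicity, is also at most $e^{(\Delta+\varepsilon)E}$.

(b) Let $\Delta>0$. For all but countably many $\delta\in(0,\Delta)$ there are constants $0<\xi_0<\xi_1$ with the following property. For all large $E$ and every $\Omega\in[e^{\delta E},2e^{\delta E}]$, some eigenvalue satisfies
$$\xi_0E<\operatorname{Re}\lambda<\xi_1E,\qquad|\operatorname{Im}\lambda-\Omega|<E.$$
Consequently, the number $\mathcal N(E)$ of eigenvalues with $\operatorname{Re}\lambda\ge1$ satisfies
$$\lim_{E\to\infty}\frac{\log\mathcal N(E)}E=\frac1{T_N}-\frac1{T_{\max}}.$$

(c) If $\tau_N<P/2\le\tau_b$, the largest real eigenvalue is $e^{(\Delta+o(1))E}$. This includes every CJ wave with $\Delta>0$.

These are spectral statements, and the proofs do not give a numerical threshold for $E$.

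### Method

The key idea of [Z1] is to diagonalize the eigenvalue equation approximately at high frequency. A variable-coefficient conjugation or gap lemma then removes the remainder, provided its decay beats the growth of the diagonal flow.

We use this idea with the *local* large parameter $|\lambda|/\omega(x)$. The diagonal flow can now grow like $e^{CE}$. However, that growth is bounded by a fixed power of $|\lambda|/\omega$, so finitely many diagonalization steps suffice. Where $\omega\asymp|\lambda|$ there are turning layers, which we solve by Laplace integrals.

Constants $C$ below are independent of $E$ and $\lambda$.

## 2. The stability function

On the profile, $\tau'=\rho f(\tau)$, where $f=(H(\tau_b)-H)/H'$ and $H'=\tau(c^2-1)/(\gamma-1)$. The function $f$ is smooth on $[\tau_N,\tau_b]$ and positive except at $\tau_b$. If $q<q_{CJ}$, it is a smooth multiple of $z$. In the CJ case, $f=(\tau_b-\tau)/2$ is a constant multiple of $z^{1/2}$. We have
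$$\omega'=a\omega^2,\quad a:=\frac{(p-\tau)f}{T^2},\qquad \sigma:=\frac{(\gamma-1)qrE}{T^2}=\frac{\omega f\tau(c^2-1)}{T^2}.\tag{2.1}$$

The left eigenvectors of $A$ are
$$\begin{aligned}
\ell_\pm&=\tau(dp\pm c\,du)=(-p,\ -(\gamma-1)u\pm c\tau,\ \gamma-1,\ -(\gamma-1)q),\\
\ell_0&=\tau(dp+c^2d\tau)=((\gamma-1)p,\ -(\gamma-1)u,\ \gamma-1,\ -(\gamma-1)q),\\
\ell_z&=(0,0,0,-(\gamma-1)q).
\end{aligned}$$
The reciprocals of their eigenvalues are $\Lambda_\pm=1/(1\pm c)$ and $\Lambda_0=\Lambda_z=1$. Only $\Lambda_-$ is negative.

The index $j$ will range over $\{-,0,+\}$. The three $\ell_j$ span a subspace independent of $\tau$, and
$$dT=\sum g_j\ell_j,\qquad g_0=\frac1\gamma,\qquad g_\pm=\frac{\gamma-1}{2\gamma}.$$

The adjoint equation is $\ell'A=\ell(\lambda-R_U)$. It makes $\ell AV$ constant for solutions $V$ of the differential equation in (1.1). Write
$$\ell=\ell^\flat+\chi\ell_z,\qquad \ell^\flat=\sum w_j\ell_j,\qquad \eta=\sum w_j,\qquad \mu=\eta+\chi.$$
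Since $\ell R_U=\mu(\sigma\,dT-\rho\ell_z)$, the adjoint equation becomes
$$(\ell^\flat)'=\sum\Lambda_j(\lambda w_j-g_j\sigma\mu)\ell_j,\qquad \chi'=\lambda\chi+\rho\mu.\tag{2.2}$$

Put $\kappa=z^{1/4}$ and $w_z=\kappa\chi$. This weight lets us treat overdriven and CJ waves together. With smooth functions $B_{jk}(\tau)$ coming from the derivatives of the $\ell_j$, we get
$$\begin{aligned}
w_j'&=\Lambda_j\bigl(\lambda w_j-g_j\sigma(\eta+w_z/\kappa)\bigr)+\tau'\textstyle\sum_{k\in\{-,0,+\}}B_{jk}w_k,\\
w_z'&=(\lambda+\tfrac34\rho)w_z+\rho\kappa\eta.
\end{aligned}\tag{2.3}$$

Let $\mathcal S$ be the algebra of polynomials in $1/E$ whose coefficients $g(\tau)$ are smooth on $[\tau_N,\tau_b)$ and have $(f\partial_\tau)^kg$ bounded for every $k\ge0$. It contains $\kappa$ and all smooth functions on $[\tau_N,\tau_b]$. Differentiation in $x$ maps $\omega^k\kappa\mathcal S$ into $\omega^{k+1}\kappa\mathcal S$.

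We have $f\in\kappa^2\mathcal S$. By (2.1), also $\sigma\Lambda_j\in\omega\kappa^2\mathcal S$, even in the CJ case. Let $\Lambda$ be the diagonal matrix of the four reciprocal eigenvalues, and let $\Pi$ be the projection onto the $z$ component. Then (2.3) has the form
$$w'=(\lambda\Lambda+G_0)w,\qquad G_0=\tfrac34\rho\Pi+G,\qquad G\in\omega\kappa\mathcal S,\qquad \int_x^\infty\omega\kappa=4E\kappa(x).\tag{2.4}$$

For $\operatorname{Re}\lambda>0$, the backward propagator of $\lambda(\Lambda-\Lambda_-)+\frac34\rho\Pi$ has norm at most 1 and fixes the coordinate vector $e_-$. Volterra iteration gives a unique solution $w$ such that
$$y:=e^{-\lambda\int_0^x\Lambda_-}w\to e_-\quad\text{as }x\to\infty.$$
It is analytic in $\lambda$, real for real $\lambda$, and satisfies
$$|y(x)-e_-|\le e^{CE\kappa(x)}-1.\tag{2.5}$$
From now on $w$ denotes this solution or a stated multiple of it.

Define
$$b=\ell^\flat(1,1,u-p,0)^T=-c\tau\bigl[(c-1)w_++(c+1)w_-\bigr],\qquad n=\frac{\ell R}{\lambda}=\frac{T^2\sigma\mu}{E\lambda}.$$
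Since $A\bar U'=R$, we have $(\ell R)'=\lambda\ell\bar U'$. This gives the exact identity
$$n'=\lambda n+\tau'b.\tag{2.6}$$

Let $J=\tau_f-\tau_N$, so that $0<J<p(0)$ and $[U]=-J(1,1,J-p(0),0)^T$. The stability function is
$$D(\lambda):=-\frac{\ell(\lambda[U]-R)}{\lambda J}=b+(\gamma-1)J\eta+\frac nJ=\sum\alpha_jw_j+\frac nJ,\tag{2.7}$$
with everything evaluated at $x=0$. Here $\alpha_0=(\gamma-1)J$ and $\alpha_\pm=(\gamma-1)J-c\tau(c\mp1)$. Thus
$$\alpha_-<0<\alpha_0,\qquad \alpha_-<\alpha_+,\qquad n(0)=O\bigl(|w(0)|/(E|\lambda|)\bigr).\tag{2.8}$$

**Lemma 3.** The unstable eigenvalues are exactly the zeros of $D$ in $\operatorname{Re}\lambda>0$. Their eigenfunctions decay exponentially.

*Proof.* Fix $E$ and $\lambda$. By (2.5), $y_z/\kappa$ is bounded, so $\ell\to0$ at infinity. If $V$ is bounded, the constant $\ell AV=-\lambda JD$ therefore vanishes.

Conversely, suppose $D=0$. Put $Z_j=\ell_jAV$ and $Z_z=\ell_zAV/\kappa$. Then
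$$Z'=-(\lambda\Lambda+G_0)^TZ,\qquad y\cdot Z=0.$$
For large $x$, eliminate $Z_-$ using $y\to e_-$. The remaining system has a matrix converging to a diagonal matrix whose entries have negative real parts. Hence $Z$ decays exponentially.

It remains to control $\ell_-V=\Lambda_-Z_-$ in the CJ case. Integrate $Z_-'=\lambda|\Lambda_-|Z_--(G^TZ)_-$ from infinity. Since $|\Lambda_-|$ is increasing,
$$|\Lambda_-Z_-|(x)\le(\operatorname{Re}\lambda)^{-1}\sup_{[x,\infty)}|G^TZ|.\qquad\square$$

## 3. High frequencies

Put
$$s(x)=|\lambda|/\omega(x),\qquad\text{so that}\qquad s'=-|\lambda|a.$$
Block diagonal will refer to the blocks $\{-\}$, $\{+\}$ and $\{0,z\}$.

**Lemma 4.** For each integer $m\ge1$ there are matrices
$$Q=I+\sum_{k=1}^m\lambda^{-k}Q_k,\qquad M=\lambda\Lambda+\sum_{k=0}^{m-1}\lambda^{-k}M_k$$
and a constant $K_m$ with the following properties. The matrix $M$ is block diagonal, and $M_0$ is the block-diagonal part of $G_0$. For $k\ge1$, $Q_k\in\omega^k\kappa\mathcal S$ and $M_k\in\omega^{k+1}\kappa\mathcal S$. Wherever $s\ge K_m$,
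$$(Q^{-1}w)'=(M+\Theta)Q^{-1}w,\qquad |\Theta|\le C(m)\,\omega\kappa s^{-m},$$
$$|M-\lambda\Lambda-\tfrac34\rho\Pi|\le C_0\omega\kappa,$$
where $C_0$ is independent of $m$.

*Proof.* This is the classical repeated diagonalization. With $Q_0=I$, solve
$$[\Lambda,Q_{k+1}]-M_k=Q_k'-G_0Q_k+\sum_{l=1}^kQ_lM_{k-l}\qquad(0\le k<m),$$
taking $M_k$ block diagonal and $Q_{k+1}$ with zero diagonal blocks. The reciprocal differences of entries of $\Lambda$ from different blocks are smooth on $[\tau_N,\tau_b]$, including when $c(\tau_b)=1$. The stated memberships follow by induction.

The residual $Q\Theta=(\lambda\Lambda+G_0)Q-Q'-QM$ is a finite sum of terms in $\lambda^{-k}\omega^{k+1}\kappa\mathcal S$ with $k\ge m$. Taking $K_m$ large gives the estimates. $\square$

The next lemma is a version of the variable-coefficient gap lemma in the appendix of [Z1]. Write $M_-$ for the scalar $\{-\}$ block.

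**Lemma 5.** Suppose $s\ge K_m$ on $[x_0,\infty)$, and put
$$\epsilon(x)=\int_x^\infty\exp\Bigl(2C_0\int_x^{x'}\omega\kappa\Bigr)|\Theta(x')|\,dx'.$$
If $\epsilon(x_0)\le\frac12$, then on $[x_0,\infty)$
$$w=\exp\Bigl(\lambda\int_0^x\Lambda_--\int_x^\infty(M_--\lambda\Lambda_-)\Bigr)QY,\qquad |Y-e_-|\le2\epsilon(x).$$

*Proof.* The propagator $S(x,x')$ of $M-M_-I$ fixes $e_-$. For $x\le x'$, an energy estimate bounds its norm by $\exp(2C_0\int_x^{x'}\omega\kappa)$. Hence
$$Y(x)=e_--\int_x^\infty S(x,x')\Theta(x')Y(x')\,dx'$$
is solvable by contraction, with the stated bound. Since $Q\to I$ and $Y\to e_-$ at infinity, the resulting solution of (2.4) is $w$. $\square$

**Proof of Theorem 2(a).** Put $L=e^{(\Delta+\varepsilon/2)E}$. If $|\lambda|\ge L$, then $s\ge e^{\varepsilon E/2}$ everywhere. For a sufficiently large fixed $m$,
$$\epsilon(0)\le C(m)\,4E\,e^{8C_0E-m\varepsilon E/2}\to0.$$
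Lemma 5 and (2.8) give, uniformly for such $\lambda$,
$$D(\lambda)=e^{-\int_0^\infty(M_--\lambda\Lambda_-)}(\alpha_-+o(1)).$$
Thus $|D|\ge e^{-CE}$ for $|\lambda|\ge L$, and
$$D(\lambda)<0\quad\text{for real }\lambda\ge L.\tag{3.1}$$

By (2.5) and (2.8), $\lambda D(\lambda)/(\lambda+1)$ is bounded by $e^{CE}$ in the right half-plane. Divide it by the Blaschke factors of its zeros $\lambda_k$ and evaluate at $L$. This gives
$$e^{-CE}\le\prod_k\Bigl|\frac{L-\lambda_k}{L+\bar\lambda_k}\Bigr|^2\le\prod_k\Bigl(1-\frac{\operatorname{Re}\lambda_k}{L}\Bigr),$$
where the last step uses $|\lambda_k|\le L$. Hence $\sum\operatorname{Re}\lambda_k\le CEL\le e^{(\Delta+\varepsilon)E}$ for large $E$. $\square$

## 4. The layer equation

Freeze $\tau\in[\tau_N,\tau_b)$ with $\tau\ne P/2$, and set
$$\beta=\frac\sigma{a\omega}=\frac{\gamma(c^2-1)}{c^2-\gamma},\qquad \nu_j=\beta g_j\Lambda_j.$$
Direct calculation gives
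$$\sum\nu_j=1,\qquad \nu_-=-\frac{(\gamma-1)(c+1)}{2(c^2-\gamma)}.\tag{4.1}$$

- If $\tau<P/2$, then $\gamma<3$, and so $\nu_0>\nu_+>0>\nu_-$. As $\tau\uparrow P/2$, $\nu_-$ decreases strictly to $-\infty$.
- If $\tau>P/2$, then $\nu_0,\nu_+<0$ and $\nu_->1$. As $\tau\downarrow P/2$, $\nu_-$ increases strictly to $+\infty$.

The layer equation is
$$\frac{dw_j}{dt}=-\Lambda_jw_j+\frac{\nu_j}t\,\eta,\qquad \eta=\sum w_j.\tag{4.2}$$
We use three facts. The first two are standard results on singular points [CL, Chapters 4 and 5]. The third follows by averaging, starting with the highest power.

**(L1)** The residue at $t=0$ is a rank-one projection. Hence every solution has the form $w(0)+O(|t\log t|)$ with $\eta(0)=0$. The solutions with $w(0)=0$ are the multiples of one entire solution $w^\uparrow=t\nu+O(t^2)$.

**(L2)** On each ray from the origin there is a basis of solutions asymptotic at infinity to $t^{\nu_j}e^{-\Lambda_jt}(e_j+\cdots)$. The dots denote a complete asymptotic series in $1/t$.

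**(L3)** A finite sum of terms $C|t|^\alpha e^{i\vartheta|t|}$, with distinct real pairs $(\alpha,\vartheta)$, is $o(|t|^{\alpha'})$ at infinity only if all its terms with $\alpha\ge\alpha'$ vanish.

Let $\Phi(\xi)=\prod_j(\xi+\Lambda_j)^{-\nu_j}$, taken positive for $\xi>-\Lambda_-$. By (4.1), it is single-valued off $[-1,-\Lambda_-]$, and $\Phi\sim1/\xi$ at infinity. Since $\sum\nu_j\Phi/(\xi+\Lambda_j)=-\Phi'$, the Laplace integrals
$$w_j=\nu_j\int e^{t\xi}\frac{\Phi(\xi)}{\xi+\Lambda_j}\,d\xi,\qquad\text{for which}\quad \eta=t\int e^{t\xi}\Phi\,d\xi,\tag{4.3}$$
solve (4.2) whenever integration by parts produces no boundary terms.

**Lemma 6.** Let $\tau<P/2$ and $\nu_-\notin\mathbb Z$.

(i) On $i\mathbb R_+$, all three coefficients of $w^\uparrow$ in the basis (L2) are nonzero.

(ii) As $t\to+\infty$, $w^\uparrow=t^{\nu_-}e^{-\Lambda_-t}(C_-e_-+o(1))$, where $C_-\ne0$ has the sign of $\Gamma(\nu_-)$.

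*Proof.* Take a large circle in (4.3) and divide by $2\pi i$. The result is $t\nu+O(t^2)$, so it is $w^\uparrow$.

For (i), deform the circle into three vertical Hankel loops. By Watson's lemma, the loop around $-\Lambda_j$ has the $j$th expansion in (L2), multiplied by
$$C_j=\frac1{\Gamma(\nu_j)}\prod_{k\ne j}(\Lambda_k-\Lambda_j)^{-\nu_k}\ne0,$$
for suitable branches of the powers. For (ii), the rightmost branch point $-\Lambda_-$ dominates, and the product in $C_-$ is positive. $\square$

For $\tau>P/2$, (L2) shows that the solutions decaying as $t\to-\infty$ form a line. Let $w^\downarrow$ be a real such solution with $w^\downarrow_->0$ near $-\infty$. It is defined up to a positive factor.

**Lemma 7.** Let $\tau>P/2$.

(i) Suppose $\nu_-\notin\mathbb Z$. The continuation of $w^\downarrow$ through the third quadrant to $-i\mathbb R_+$ is a nonzero multiple of the basis solution with $j=-$. The value $b_0$ of $b$ on $w^\downarrow(0)$ is nonzero and has the sign of $-\Gamma(1-\nu_-)$.

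(ii) For any value of $\nu_-$, the function $\sum\alpha_jw_j^\downarrow$ takes both signs on $t<0$.

*Proof.* (i) In (4.3), take the Hadamard finite-part integral over $[-\Lambda_-,\infty)$ and multiply by $-1/\Gamma(1-\nu_-)$. By Watson's lemma, the result is asymptotic to a positive multiple of $(-t)^{\nu_-}e^{-\Lambda_-t}e_-$. We may therefore take it to be $w^\downarrow$. Rotating the ray of integration about its endpoint shows that the full expansion persists on $-i\mathbb R_+$.

Summing (4.2) and using $\xi\Phi\to1$ gives, as $t\uparrow0$,
$$\sum\Lambda_jw_j^\downarrow=-t\frac d{dt}\frac\eta t=\frac t{\Gamma(1-\nu_-)}\ \mathrm{f.p.}\!\int_{-\Lambda_-}^\infty\xi\Phi\,e^{t\xi}\,d\xi\ \longrightarrow\ -\frac1{\Gamma(1-\nu_-)}.$$
Now use $b=\tau(c^2-1)(\sum\Lambda_jw_j-\eta)$ and $\eta(0)=0$.

(ii) The function is negative near $-\infty$ because $\alpha_-<0$. Also, $\eta>0$ near $-\infty$ and $\eta(0)=0$. Let $t_0\le0$ be the smallest zero of $\eta$. For $j=0,+$,
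$$w_j^\downarrow(t_0)=\int_{-\infty}^{t_0}e^{-\Lambda_j(t_0-t)}\frac{\nu_j}t\,\eta(t)\,dt>0,$$
since $\nu_j$ and $t$ are both negative. By (2.8) and $\eta(t_0)=0$,
$$\sum\alpha_jw_j^\downarrow(t_0)=(\alpha_0-\alpha_-)w_0^\downarrow(t_0)+(\alpha_+-\alpha_-)w_+^\downarrow(t_0)>0.$$
By continuity, the function is positive just to the left of $t_0$. $\square$

## 5. Matching

A *sequence of level $\delta$* is a sequence $(E,\lambda)$ with $E\to\infty$ and $\operatorname{Re}\lambda>0$, such that $\lambda e^{-\delta E}$ has a finite nonzero limit. We pass to subsequences freely. This suffices, because any of our conclusions that failed for arbitrarily large $E$ would fail along a whole sequence.

For $\delta<\psi(P/2)$, let $\tau_1<P/2<\tau_2=P-\tau_1$ be the roots of $\psi=\delta$. Suppose a root $\tau_i$ lies in $[\tau_N,\tau_b)$. Near it, $s$ is a coordinate on the profile, and $\tau\to\tau_i$ uniformly on any range $|\log s|\le C\log E$.

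*Convergence in the layer at $\tau_i$* means locally uniform convergence in $s>0$. If $\tau_i=\tau_N$, the range of $s$ ends at the shock, where $s=|\lambda|$, and this endpoint is included.

Put $t=\lambda/(a(\tau_i)\omega)$. By (2.1), the coefficients of (2.3) converge in the layer to those of
$$\frac{dw_j}{dt}=-\Lambda_jw_j+\frac{\nu_j}t(\eta+\chi),\qquad \frac{d\chi}{dt}=-\chi,\tag{5.1}$$
frozen at $\tau_i$. We regard solutions of (4.2) as solutions of (5.1) with $\chi=0$. By the definition of $\mathcal S$, the matrix $Q$ converges in the layer to a polynomial $Q_\infty$ in $1/t$ with constant term $I$.

We now follow $w$ backward from $x=\infty$.

**Lemma 8 (falling layer).** Suppose $\tau_2\in[\tau_N,\tau_b)$, and either $\lambda$ is real or $\lambda/|\lambda|\to i$. After multiplication by nonzero constants, positive when $\lambda$ is real, $w$ converges to $w^\downarrow$ in the layer at $\tau_2$. In the nonreal case we assume $\nu_-(\tau_2)\notin\mathbb Z$.

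*Proof.* Let $x_K$ be the point of this layer where $s=K$, with $K$ large. Put $I(x)=\int_{x_K}^x\omega\kappa$. We claim that
$$I(x)\le C_1\log s(x)\qquad(x\ge x_K),$$
with $C_1$ independent of $K$. Fix $\tau^\circ\in(\tau_2,\tau_b)$. While $\tau\le\tau^\circ$, we have $(\log s)'=|a|\omega\ge\omega/C$. Afterwards, $\log s\ge E/C$ while $I\le4E$. This proves the claim.

Since $s$ increases, for $m>4C_0C_1$ we obtain
$$\epsilon(x)\le C(m)\,s(x)^{-m/2}\int_0^\infty e^{(2C_0-m/(2C_1))I}\,dI=O(s(x)^{-m/2}).$$
For $K$ large, Lemma 5 shows that a constant multiple of $w$ equals
$$e^{\int_{x_K}^xM_-}\,Q\,\bigl(e_-+O(s^{-m/2})\bigr).$$
The multiplier is positive for real $\lambda$.

A subsequence converges at $s=K$, and hence throughout the layer. Its limit solves (5.1) and has the form
$$(-t)^{\nu_-}e^{-\Lambda_-t}\bigl(\pi(1/t)+O(|t|^{-m/2})\bigr).$$
Here $\pi$ is a vector polynomial, and $\pi(0)$ is a nonzero multiple of $e_-$, positive in the real case.

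On the negative real ray this solution decays, so it is a positive multiple of $w^\downarrow$. On the imaginary ray, choose $m$ at the outset so that $\nu_--m/2<\min(\nu_0,\nu_+)<0$. Since $\chi$ is a multiple of $e^{-t}$, (L3) first gives $\chi=0$. It then excludes the basis solutions with $j=0,+$. Lemma 7(i) completes the proof. $\square$

For the next two lemmas assume that $\delta<\Delta$ and that one of the following holds.

**(A)** $0\le\delta<\psi_b$.

**(B)** $\delta>\psi_b$, $\nu_-(\tau_2)\notin\mathbb Z$, and either $\lambda$ is real or $\lambda/|\lambda|\to i$.

In case (B), $\tau_2\in(\tau_N,\tau_b)$. Define the *core* to be $\{x\ge0:s\le E^{-7}\}$. It is an interval because $T$ is concave in $\tau$. Its left endpoint $x_c$ satisfies $\tau(x_c)\to\tau_c:=\max(\tau_1,\tau_N)$.

By (2.2) and the definition of $n$,
$$|(\ell^\flat)'|\le C|\lambda||\Lambda|\,(|\ell^\flat|+E|n|).\tag{5.2}$$
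Put $\zeta=En$. On a transition range $E^{-7}\le s\le1$ next to either layer, (5.2) and (2.6) give
$$\Bigl|\frac{d\ell^\flat}{ds}\Bigr|\le C(|\ell^\flat|+|\zeta|),\qquad \Bigl|\frac{d\zeta}{ds}\Bigr|\le C\Bigl(|\zeta|+\frac{|\ell^\flat|}s\Bigr).\tag{5.3}$$

**Lemma 9 (core).** After multiplication of $w$ by nonzero constants, positive for real $\lambda$, the vector $\ell^\flat(x_c)$ converges and $n(x_c)\to n_c\ne0$. In case (A), $n_c>0$. In case (B),
$$\eta(x_c)\to0,\qquad b(x_c)\to b_0,\qquad n_c=-b_0(\tau_2-\tau_c),$$
where $b_0$ is given by Lemma 7 at $\tau_2$.

*Proof.* Consider the part of the core where $\kappa\ge E^{-2}$. There $|\Lambda|\le C\kappa^{-2}\le CE^4$, and $\int\omega\,dx\le8E\log E$. Hence
$$\int E|\lambda||\Lambda|\,dx=O(E^{-1}\log E).$$
Suppose $(\ell^\flat,n)$ is bounded at the right endpoint $x_r$ of this part. Since $\int\tau'\,dx$ is bounded, Gronwall's inequality applied to (5.2) and (2.6) gives, uniformly on this part,
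$$\ell^\flat(x)=\ell^\flat(x_r)+o(1),\qquad n(x)=n(x_r)-\int_{\tau(x)}^{\tau(x_r)}b\,d\tau+o(1).\tag{5.4}$$

*Case (A).* Here $\kappa(x_r)=E^{-2}$. Divide $w$ by $\exp(\lambda\int_0^{x_r}\Lambda_-)$. By (2.5), $w$ is then uniformly bounded on $[x_r,\infty)$, and $\ell^\flat(x_r)\to\ell_-(\tau_b)$. By (2.6),
$$n(x_r)=-\int_{x_r}^\infty e^{-\lambda(x-x_r)}\tau'b\,dx\to0.$$
The function $b$ in (5.4) therefore converges to
$$-c\tau(c+1)\big|_{\tau_b}-2(\gamma-1)(\tau_b-\tau)<0.$$
Thus $n_c>0$.

*Case (B).* Here $s(x_r)=E^{-7}$ and $\tau(x_r)\to\tau_2$. Normalize $w$ as in Lemma 8, so that $\ell^\flat$ and $\zeta$ are bounded at $s=1$. The second inequality in (5.3) gives
$$|\zeta(s)|\le C(1+|\log s|)\Bigl(1+\sup_{[s,1]}|\ell^\flat|\Bigr).$$
Since $\log s$ is integrable, the first inequality and Gronwall's lemma bound $\ell^\flat$ uniformly. Hence $n(x_r)=O(E^{-1}\log E)$, and
$$|\ell^\flat(s)-\ell^\flat(s_0)|\le Cs_0(1+|\log s_0|)\qquad(E^{-7}\le s\le s_0\le1).$$
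Let $E\to\infty$ and then $s_0\to0$. We find $\ell^\flat(x_r)\to\sum w_j^\downarrow(0)\ell_j(\tau_2)$.

The third entry of this row vector is $(\gamma-1)\eta(0)=0$. Its product with $(1,1,u-p,0)^T$ is therefore independent of $\tau$ and equals $b_0$. Now apply (5.4). $\square$

**Lemma 10 (rising layer).** Assume also that $\delta\ge0$. Divide the solution of Lemma 9 by $En_c$. The result converges, in the layer at $\tau_1$, to a positive multiple of $w^\uparrow$.

*Proof.* At $s=E^{-7}$ we now have $\ell^\flat=O(1/E)$ and $\zeta=1+o(1)$. As long as $|\zeta|\le2$ and $s\le1$, (5.3) gives
$$|\ell^\flat|\le C(E^{-1}+s),\qquad |\zeta-1|\le Cs+CE^{-1}\log E+o(1).$$
These bounds therefore hold up to some fixed $s_0>0$.

Since $\mu=\lambda\zeta/(T^2\sigma)$, every subsequential limit solves (5.1) with
$$w_j=O(t),\qquad \mu=\frac{t+O(t^2)}{\beta T^2}.$$
Thus $\chi=\mu-\eta$ is $O(t)$. Being a multiple of $e^{-t}$, it vanishes. By (L1), the limit is $w^\uparrow/(\beta T^2)$, and $\beta(\tau_1)>0$. $\square$

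## 6. Real eigenvalues

We prove Theorem 1 and Theorem 2(c) by finding sign changes of $D$ on $(0,\infty)$. The following four cases are exhaustive.

**Case 1: $\tau_N>P/2$.** Fix $\lambda>0$. Then $\delta=0$ and $\tau_2=\tau_N$. By Lemma 8 and (2.8), a positive multiple of $D(\lambda)$ converges to
$$\sum\alpha_jw_j^\downarrow\bigl(\lambda/a(\tau_N)\bigr).$$
By Lemma 7(ii), two fixed values of $\lambda$ give opposite signs. So $D$ has a positive zero for all large $E$.

**Case 2: $\tau_N=P/2$.** Take $\lambda=e^{\delta E}$ with $\psi_b<\delta<0$ and $\nu_-(\tau_2)\notin\mathbb Z$. Then (B) holds and $x_c=0$. By Lemma 9 and (2.7), a positive multiple of $D(\lambda)$ converges to
$$b_0\Bigl(1-\frac{\tau_2-\tau_N}J\Bigr)=b_0\,\frac{\tau_f-\tau_2}J.$$
This has the sign of $-\Gamma(1-\nu_-(\tau_2))$, which changes infinitely often as $\delta\uparrow0$. Hence $D$ has more than any prescribed number of positive zeros once $E$ is large.

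**Case 3: $\tau_b<P/2$.** Fix $\lambda>0$. Then (A) holds with $\delta=0$ and $\tau_1=\tau_N$. By Lemma 10, a positive multiple of $D(\lambda)$ converges to
$$\sum\alpha_jw_j^\uparrow\bigl(\lambda/a(\tau_N)\bigr).$$
This is positive for small $\lambda$, because $w^\uparrow=t\nu+O(t^2)$ and
$$\sum\alpha_j\nu_j=(\gamma-1)J+c\tau\beta g_+\Bigl(\frac{c+1}{c-1}-\frac{c-1}{c+1}\Bigr)>0.$$
Together with (3.1), this gives a positive zero for all large $E$.

**Case 4: $\tau_N<P/2\le\tau_b$.** Call $\delta\in(0,\Delta)$ *admissible* if $\delta\ne\psi_b$, $\nu_-(\tau_1)\notin\mathbb Z$, and, when $\delta>\psi_b$, also $\nu_-(\tau_2)\notin\mathbb Z$. Take $\lambda=e^{\delta E}$ with $\delta$ admissible.

Let $w_\perp=(w_0,w_+,w_z)$. By (2.8), we can choose $\varepsilon_0>0$ so that, for large $E$, $D$ has the sign of $-w_-(0)$ whenever $|w_\perp(0)|\le\varepsilon_0|w_-(0)|$.

Let $x_K$ be the point of the rising layer where $s=K$. On $[0,x_K]$ we have $|G_0|\le C\lambda/K$. Moreover $\Lambda_-<0$, while the other entries of $\Lambda$ are bounded below by a positive constant. For large $K$, the cone $|w_\perp|\le\varepsilon_0|w_-|$ is therefore invariant as $x$ decreases. Within it, $w_-$ cannot change sign.

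By Lemmas 10 and 6(ii), $w(x_K)$ lies in this cone when first $K$ and then $E$ are large. We conclude that, for large $E$,
$$\operatorname{sign}D(e^{\delta E})=\begin{cases}-\operatorname{sign}\Gamma(\nu_-(\tau_1)),&\delta<\psi_b,\\[2pt]
-\operatorname{sign}\bigl[\Gamma(\nu_-(\tau_1))\,\Gamma(1-\nu_-(\tau_2))\bigr],&\delta>\psi_b.\end{cases}\tag{6.1}$$

For each large integer $k$, let $\delta_k$ be the level at which $\nu_-(\tau_1)=-k$. Then $\delta_k\uparrow\Delta$, and $\delta_k\ne\psi_b$ for large $k$. Since $c(\tau_1)c(\tau_2)=\gamma$, formula (4.1) gives
$$\nu_-(\tau_1)+\nu_-(\tau_2)=\frac{\gamma-1}{2\gamma}\in\bigl(0,\tfrac12\bigr).$$
So the two Gamma factors never have poles at the same level, and the right side of (6.1) changes sign across $\delta_k$.

Given $\varepsilon>0$, there is therefore a real eigenvalue with $|E^{-1}\log\lambda-\delta_k|<\varepsilon$ for all large $E$. This completes the proof of Theorem 1. Together with Theorem 2(a), it also proves Theorem 2(c). $\square$

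## 7. Exponentially many oscillatory eigenvalues

We prove Theorem 2(b). Let $\Delta>0$, and fix $\delta$ admissible in the sense of Case 4. That definition makes sense for any $\tau_b$ and excludes only countably many levels. Define the affine functions
$$\varphi_j(v)=\int_{\tau_N}^{\tau_1}\nu_j\,\frac{p-\tau}{T^2}\,d\tau-\frac{\Lambda_j(\tau_N)}{a(\tau_N)}\,v.$$
Since $\nu_0>\nu_+>\nu_-$, the function $\varphi_0$ is strictly largest near $v=0$. Since only $\Lambda_-$ is negative, $\varphi_-$ is strictly largest for large $v$.

Choose $0<\xi_0<\xi_1$ with $\varphi_0$ strictly largest at $\xi_0$ and $\varphi_-$ strictly largest at $\xi_1$. Put
$$\mathcal B=\{\xi:\ \xi_0<\operatorname{Re}\xi<\xi_1,\ |\operatorname{Im}\xi|<1\},\qquad \lambda=i\Omega+E\xi.$$

Suppose, for a contradiction, that along some sequence $E\to\infty$, $\Omega\in[e^{\delta E},2e^{\delta E}]$, the function $D(i\Omega+E\xi)$ has no zeros in $\mathcal B$. We may assume that $\Omega e^{-\delta E}$ converges. In Steps 1–3, $\xi$ may vary with $E$, so the conclusions hold uniformly on $\mathcal B$.

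### Step 1: conjugation between the shock and the rising layer

Let $x_K$ be the point of the rising layer where $\omega=\Omega/K$. It does not depend on $\xi$, and $s(x_K)\to K$. On $[0,x_K]$ we have $a\ge1/C$ and $3\le s\le|\lambda|$. Since $\operatorname{Re}\lambda\le C\log|\lambda|$, (2.1) gives
$$\int_x^{x_K}\omega\le C\log s(x),\qquad (x_K-x)\operatorname{Re}\lambda\le Cs(x)\frac{\log|\lambda|}{|\lambda|}\le C\log s(x).$$
The last inequality holds because $(\log s)/s$ decreases for $s\ge3$.

Let $S'=MS$ with $S(x_K)=I$. As $\Lambda$ is real and diagonal, $\operatorname{Im}\lambda$ does not enter the leading term of the energy estimate. Hence
$$|S(x)^{\pm1}|\le s(x)^{C_2},$$
with $C_2$ independent of $m$ and $K$, provided $K\ge2K_m$.

Fix $m$ with $3C_2-m<\nu_-(\tau_1)-1$. The vector $Z=S^{-1}Q^{-1}w$ satisfies $Z'=S^{-1}\Theta SZ$, and
$$\int_0^x|S^{-1}\Theta S|\le Cs(x)^{2C_2-m}.$$
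Put $W(x)=S(x)Z(0)$. For large $K$, Gronwall's inequality gives
$$W'=MW,\qquad w(0)=Q(0)W(0),\qquad |Q^{-1}w-W|\le Cs^{3C_2-m}|w(x_K)|,\tag{7.1}$$
with $C$ independent of $K$. This is the conjugation argument of [Z1], with powers of $s$ in place of exponential weights.

### Step 2: the amplitudes at the layer

The exponent $\nu_0$ is the largest of the three. By Lemma 6(i), $w^\uparrow/w_0^\uparrow\to e_0$ at infinity along $i\mathbb R_+$. For $K$ large and fixed, Lemma 10 therefore shows that $w_0(x_K)\ne0$ on $\mathcal B$ when $E$ is large.

Normalize $w$ by $w_0(x_K)=1$, and let $\widetilde D$ be the corresponding multiple of $D$. It is analytic in $\xi$ and has no zeros in $\mathcal B$. By (7.1), choosing $K$ large makes $W(x_K)$ as close to $e_0$ as we wish.

We claim that $|W_-(x_K)|$ stays bounded away from zero. Otherwise, along a subsequence, $W_-\to0$ throughout the part $s>K$ of the layer. Passing to the limit in (7.1) would give
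$$(Q_\infty^{-1}w^\uparrow)_-=o(|t|^{\nu_-})\qquad(t\to i\infty).$$
But by Lemma 6(i), the expansion of the left side contains $C_-t^{\nu_-}e^{-\Lambda_-t}$ with $C_-\ne0$. This contradicts (L3).

### Step 3: the amplitudes at the shock

Put $h=E^{-1}+s^{-1}$, so that $\int_0^{x_K}\omega h\,dx=O(1)$. On this interval $\kappa$ is bounded below. By (2.3) and Lemma 4,
$$W_\pm'=\bigl(\lambda\Lambda_\pm-\nu_\pm a\omega+O(\omega h)\bigr)W_\pm.$$
For the remaining block, put $X=W_0+W_z/\kappa$. Then
$$\begin{aligned}
X'&=(\lambda-\nu_0a\omega)X+O(\omega h)(|X|+|W_z|),\\
W_z'&=\lambda W_z+O(\omega h)(|X|+|W_z|).
\end{aligned}$$

While the ratio $\varrho=|W_z/X|$ is at most 1, it satisfies
$$-\varrho'\le\omega(-\nu_0a\varrho+Ch),\qquad\text{where }\nu_0a\ge1/C.$$
For large $K$ and $E$, it follows that $\varrho\le1$ on $[0,x_K]$. It also follows that $\varrho(0)\to0$, because $h\le2/E$ on the subinterval $s\ge E$, over which $\int\omega\to\infty$. Therefore
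$$X'/X=\lambda-\nu_0a\omega+O(\omega h),\qquad W_0(0)=(1+o(1))X(0).$$

By (2.1),
$$a\omega\,dx=E\,\frac{p-\tau}{T^2}\,d\tau,\qquad \int_0^{x_K}\Lambda_j\,dx=\int_{K/\Omega}^1\frac{\Lambda_j}a\,d(1/\omega)\ \longrightarrow\ \frac{\Lambda_j(\tau_N)}{a(\tau_N)}.$$
The limit follows by dominated convergence, since $\tau\to\tau_N$ for each fixed value of $\omega$.

Integrating from $x_K$ to $0$ and using Step 2, we obtain
$$|W_j(0)|=e^{E(\varphi_j(\operatorname{Re}\xi)+o(1))}\quad(j=-,0),$$
$$|W_+(0)|\le e^{E(\varphi_+(\operatorname{Re}\xi)+o(1))},\qquad W_z(0)=o(|W_0(0)|).$$
Finally, (2.7), (2.8) and (7.1) give
$$\widetilde D=\sum(\alpha_j+o(1))W_j(0),\qquad\text{with }\alpha_0\ne0,\ \alpha_-\ne0.$$

### Step 4: existence of zeros

Since $\widetilde D$ has no zeros, the functions $u_E=E^{-1}\log|\widetilde D|$ are harmonic on $\mathcal B$. By Step 3 they are uniformly bounded above. They converge to $\varphi_0(\operatorname{Re}\xi)$ near the left edge of $\mathcal B$, and to $\varphi_-(\operatorname{Re}\xi)$ near the right edge.

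By Harnack's inequality, a subsequence converges locally uniformly to a harmonic function on $\mathcal B$. This function equals $\varphi_0(\operatorname{Re}\xi)$ on an open set, hence everywhere. But near the right edge it equals $\varphi_-(\operatorname{Re}\xi)>\varphi_0(\operatorname{Re}\xi)$. This is a contradiction.

Thus, for large $E$, every box $i\Omega+E\mathcal B$ with $\Omega\in[e^{\delta E},2e^{\delta E}]$ contains an eigenvalue. At least $e^{\delta E}/(2E)$ of these boxes are pairwise disjoint. Letting $\delta\uparrow\Delta$ through admissible values gives
$$\liminf_{E\to\infty} E^{-1}\log\mathcal N(E)\ge\Delta.$$
Since $\mathcal N(E)\le\sum\operatorname{Re}\lambda_k$, Theorem 2(a) gives the matching upper bound. $\square$
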